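\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{definition*}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{thm}{Theorem}

\newcommand{\Adv}{\mathbf{Adv}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{The Advantage of Many-Round Feistel Ciphers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $r$-round Luby--Rackoff cipher is the Feistel network on $2n$ bits with independent, uniformly random round functions. Let $N=2^n$, and let $\Adv_r(q)$ be the best advantage in distinguishing this cipher from a random permutation with $q$ adaptive encryption and decryption queries. Six rounds are known to keep the advantage small until $q$ is close to $N$. The rate at which further rounds reduce it has remained undetermined, as upper bounds such as $O((q/N)^{\lfloor r/6\rfloor})$ are far from the generic attacks of Patarin (2001, 2004). We prove that for every fixed $r\geq 12$ and $\varepsilon>0$, and all $2\leq q\leq N^{1-\varepsilon}$,
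\begin{equation*}
\Adv_r(q)=\begin{cases}
\Theta\left(q^2/N^{k}\right) & r=2k+1,\\
\Theta\left(\min\left\{q^2/N^{k},\,q/N^{k-1/2}\right\}\right) & r=2k+2.
\end{cases}
\end{equation*}
In this range, therefore, non-adaptive chosen plaintext attacks are optimal up to a constant factor, and every two additional rounds divide the advantage by $\Theta(N)$.
\end{abstract}

\maketitle

\section{Introduction}
For a positive integer $n$, let $N:=2^n$, $G:=\{0,1\}^n$ and $\Omega:=G^2$, and write $+$ for bitwise XOR. A function $f:G\to G$ defines a permutation $\psi_f(u,v):=(v,u+f(v))$ of $\Omega$, called a Feistel round.

\begin{definition*}
The $r$-round Luby--Rackoff cipher is $\Psi_r:=\psi_{f_r}\circ\cdots\circ\psi_{f_1}$, where $f_1,\dots,f_r$ are independent uniformly random functions. An adversary makes $q$ adaptive queries to a permutation of $\Omega$ and to its inverse, and then accepts or rejects. Its advantage is the absolute difference between its acceptance probabilities on $\Psi_r$ and on a uniformly random permutation. The maximal advantage over all adversaries, with no limit on computation, is denoted by $\Adv_r(q)$.
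\end{definition*}

This is the standard idealization of ciphers such as DES. Its basic quantitative question is how much security a given number of rounds provides.

\begin{problem}\label{problem}
For a fixed number of rounds $r$, determine $\Adv_r(q)$ up to a constant factor.
\end{problem}

The cipher is described by $rN$ elements of $G$, so $O(N)$ queries give a constant advantage. The range of interest is thus $q=O(N)$.

Luby and Rackoff \cite{LR} introduced the construction, and the classical bound for four rounds is
\begin{equation}\label{eq:LR}
\Adv_4(q)=O(q^2/N).
\end{equation}
It is tight for $q\leq\sqrt N$ \cite{P91,AV}. Maurer and Pietrzak \cite{MP} showed that, for every $\varepsilon>0$, sufficiently many rounds withstand $N^{1-\varepsilon}$ queries, and Hoang and Rogaway \cite{HR} obtained by coupling that
\begin{equation}\label{eq:HR}
\Adv_{6j-1}(q)=O\left(q\,(4q/N)^j\right).
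\end{equation}
Patarin \cite{P98,P03,P04} studied small numbers of rounds, and gave the six-round bounds
\begin{equation}\label{eq:six}
\Adv_6(q)=O\left(q^2/N^2+q^4/N^3\right),\qquad \Adv_6(q)=O(q/N).
\end{equation}
The second of these rests on his mirror theory. A complete proof, for $q$ up to $N/\mathrm{poly}(n)$, is due to Cogliati, Dutta, Nandi, Patarin and Saha \cite{CDNPS}. The composition inequality $\Adv_{r+r'}\leq 2\,\Adv_r\Adv_{r'}$ \cite{V,MPR} turns \eqref{eq:LR} and \eqref{eq:six} into bounds for many rounds, for example
\begin{equation}\label{eq:comp}
\Adv_r(q)=O\left((q/N)^{\lfloor r/6\rfloor}\right).
\end{equation}

In the other direction, Patarin \cite{P01,P04} computed the joint law of two outputs of $\Psi_r$, and derived attacks that count pairs of queries with related differences. The bias behind these attacks falls by a factor $N$ every two rounds, whereas \eqref{eq:HR} and \eqref{eq:comp} gain a factor $N/q$ every six rounds. The known bounds therefore leave room for much stronger attacks, based on adaptivity or on larger sets of queries. We show that there are none.

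\begin{thm}\label{thm:main}
Fix $r\geq 12$ and $\varepsilon>0$, and let $k:=\lfloor (r-1)/2\rfloor$. For all sufficiently large $n$ and all $2\leq q\leq N^{1-\varepsilon}$,
\begin{equation*}
\Adv_r(q)=\begin{cases}
\Theta\left(\dfrac{q^2}{N^{k}}\right) & r\text{ odd},\\[3mm]
\Theta\left(\min\left\{\dfrac{q^2}{N^{k}},\,\dfrac{q}{N^{k-1/2}}\right\}\right) & r\text{ even},
\end{cases}
\end{equation*}
with constants depending only on $r$ and $\varepsilon$. The lower bounds are attained with non-adaptive encryption queries.
\end{thm}

For instance, with $r=12$ and $q=N^{3/4}$, the bound \eqref{eq:comp} is $O(N^{-1/2})$, while the advantage is $\Theta(N^{-15/4})$. Theorem \ref{thm:main} solves Problem \ref{problem} in the range $q\leq N^{1-\varepsilon}$ for all but finitely many $r$. It does not cover $5\leq r\leq 11$, or $q=N^{1-o(1)}$.

The proof splits the density of $\Psi_r$ on the symmetric group into Fourier levels. Level $2$ describes the attacks on pairs. The other bounded levels are estimated by counting collision patterns, and a cluster expansion shows that the adversary cannot see the remaining ones. Comparing transcript probabilities from one side only is Patarin's H-coefficient method \cite{P08}. Level-by-level Fourier estimates were used for sums of permutations by Eberhard \cite{Eb} and Dinur \cite{Din}, and the expansion in Section \ref{sec:cluster} is a finite form of the polymer expansions of statistical mechanics \cite{KP}. The lower bound for even $r$ uses an anti-concentration lemma of Gilboa and Gueron \cite{GG}.

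\section{Notation and Preliminaries}
Throughout, $r,\varepsilon,k,n,q$ are as in Theorem \ref{thm:main}. Put $M:=N^2$ and $\eta:=q/N\leq N^{-\varepsilon}$, and let $(M)_j$ be the falling factorial. Implied constants may depend on $r$, $\varepsilon$ and other parameters that are declared fixed, but never on $n$, $q$ or the adversary. The \emph{path} of an input $(x_0,x_1)$ is given by $x_{h+1}=x_{h-1}+f_h(x_h)$, and its output is $(x_r,x_{r+1})$. Translations of $\Omega$ can be absorbed in the first two or last two round functions. Hence the law of $\Psi_r$ is invariant under composition with translations on either side.

A \emph{partial permutation} is a set of pairs $(z,w)\in\Omega^2$ with distinct inputs $z$ and distinct outputs $w$. We identify a permutation with its graph. We may assume that the adversary is deterministic and makes exactly $q$ queries, none of which has an answer it already knows. Its \emph{transcript} $\tau$ is then a partial permutation of size $q$, and a possible transcript occurs exactly when it is contained in the oracle. Unless stated otherwise, the oracle is a uniformly random permutation $\pi$. Given the past, each answer is then uniform on at least $M/2$ values. Since $(M)_q\geq M^q/2$, every set $U$ of pairs satisfies
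\begin{equation}\label{eq:contain}
\Pr(U\subseteq\tau)\leq 2M^{-|U|}.
\end{equation}
Let $g$ be the density of the law of $\Psi_r$ with respect to the uniform law, and let $\rho:=\E[g(\pi)\mid\tau]$ be the likelihood ratio of the transcript. Then
\begin{equation}\label{eq:adv}
\Adv_r(q)=\max\tfrac12\,\E|\rho-1|,
\end{equation}
where the maximum is over the query strategies.

We use standard facts on representations of the symmetric group \cite{Dia,Sa}. The irreducible representations of $\mathrm{Sym}(\Omega)$ are indexed by partitions $\lambda$ of $M$, and the \emph{level} of $\lambda$ is $M-\lambda_1$. By Young's rule, the permutation module on $\ell$-tuples of distinct points contains only levels at most $\ell$. For $M\geq 2\ell$, its part of level $\ell$ is $\bigoplus_{\nu\vdash\ell}S^{(M-\ell,\nu)}\otimes S^{\nu}$, where $S_\ell$, which permutes the coordinates, acts on the second factor.

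Let $g_\ell$ be the projection of $g$ on the isotypic components of level $\ell$, and let $\rho_\ell:=\E[g_\ell(\pi)\mid\tau]$. Thus $\rho_0=1$, and $\E\rho_\ell=0$ for $\ell\geq1$. These projections commute with left and right multiplication. For a partial permutation $\gamma$, let
\begin{equation*}
u_\gamma(\pi):=(M)_{|\gamma|}\,\one[\gamma\subseteq\pi].
\end{equation*}
This is a probability density, and it is orthogonal to all levels above $|\gamma|$.

Finally, we describe level $2$. For nonzero $d,d'\in\Omega$, let
\begin{equation*}
e(d,d'):=\Pr\left(\Psi_r(z)+\Psi_r(z+d)=d'\right)-\frac1{M-1},
\end{equation*}
which does not depend on $z$. For nonzero $a,b\in G$, let $\kappa(a,b):=\one[a=b]-\frac1{N-1}$. Both kernels are defined to be $0$ when an argument is $0$, and both have zero row and column sums. For $d=(\delta_0,\delta_1)$ and $d'=(\delta_r,\delta_{r+1})$, put
\begin{equation*}
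e_0(d,d'):=\begin{cases}
N^{-k}\,\one[\delta_1=\delta_r=0]\,\kappa(\delta_0,\delta_{r+1})+N^{-k-1}\kappa(\delta_1,\delta_r) & r\text{ odd},\\
N^{-k-1}\left(\one[\delta_1=0]\,\kappa(\delta_0,\delta_r)+\one[\delta_r=0]\,\kappa(\delta_1,\delta_{r+1})\right) & r\text{ even}.
\end{cases}
\end{equation*}
Then
\begin{subequations}\label{eq:two}
\begin{align}
e(d,d')&=e_0(d,d')+O(N^{-r}),\label{eq:e}\\
g_2(\pi)&=(M-3)\sum_{\{z,z'\}\subseteq\Omega}e\left(z+z',\pi(z)+\pi(z')\right).\label{eq:g2}
\end{align}
\end{subequations}
The first formula is a version of Patarin's two-point computation. Both are derived in the appendix. Note that every row and every column of $e$ and of $e_0$ has absolute sum $O(N^{-k})$.

\section{Proof of Theorem \ref{thm:main}}
We begin with $\rho_2$. List the transcript in the order of the queries as $(z_j,w_j)_{j=1}^q$, with $z_j=(x_0^j,x_1^j)$ and $w_j=(x_r^j,x_{r+1}^j)$. Split \eqref{eq:g2} according to how many of $z,z'$ occur in $\tau$. As $e$ has zero row and column sums, a sum over the points outside $\tau$ is the negative of the sum over those in $\tau$. This gives
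\begin{align*}
\frac{\rho_2}{M-3}={}&\sum_{i<j}e(z_i+z_j,w_i+w_j)+\frac1{M-q}\sum_{i,j,j'}e(z_i+z_j,w_i+w_{j'})\\
&+\frac1{2(M-q)_2}\sum_{i,j,i',j'}e(z_i+z_j,w_{i'}+w_{j'}).
\end{align*}
Summing over $j'$ first, the triple sum is $O(q^2N^{-k})$ and the quadruple sum is $O(q^3N^{-k})$. For even $r$ the triple sum is in fact $O(q^2N^{-k-1})$: use \eqref{eq:e}, sum the first term of $e_0$ over $j$, and sum the second over $j'$. Hence, with $\Lambda:=\sum_{i<j}e_0(z_i+z_j,w_i+w_j)$,
\begin{equation}\label{eq:rho2}
\rho_2=(M-3)\Lambda+\begin{cases}O(q^2/N^k)& r\text{ odd},\\ O(q/N^k)& r\text{ even}.\end{cases}
\end{equation}
Write $\Gamma(q)$ for the expression inside $\Theta(\cdot)$ in Theorem \ref{thm:main}.

\begin{proposition}\label{prop:upper}
For every adversary, $\E|\rho_2|=O(\Gamma(q))$.
\end{proposition}
\begin{proof}
Averaging over the answer to query $j$ gives $\E|e_0(z_i+z_j,w_i+w_j)|=O(N^{-k}/M)$ for $i<j$. So $\E|\rho_2|=O(q^2/N^k)$ for both parities.

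Now let $r$ be even. Then $\Lambda=N^{-k-1}(X+X')$, where
\begin{equation*}
X:=\sum_{j=1}^q\xi_j,\qquad \xi_j:=\sum_{i<j}\one[x_1^i=x_1^j]\,\kappa(x_0^i+x_0^j,x_r^i+x_r^j),
\end{equation*}
and $X'$ is obtained by replacing each $x_h$ with $x_{r+1-h}$. By symmetry it suffices to show that $\E|X|=O(q/\sqrt N)$.

If query $j$ is a decryption, the conditional expectation of $|\xi_j|$ given the past is at most $4q/M$. Such queries contribute $O(q^2/M)$ in total.

If it is an encryption, then $\xi_j=F_j(x_r^j)$ for a function $F_j$ on $G$ that is determined by the past and has sum zero. Put $F_j:=0$ for decryptions. Let $H$ be the number of pairs of queries that agree in both $x_1$ and $x_0+x_r$. Each pair does so with probability at most $2/N$, so $\E H\leq q$. Since
\begin{equation*}
|F_j(v)|\leq\#\{i<j\mid x_1^i=x_1^j,\ x_0^i+x_r^i=x_0^j+v\}+\frac q{N-1},
\end{equation*}
the quantity $V_j:=\sum_vF_j(v)^2$ is $O(q+H)$, and $\E V_j=O(q)$. Given the past, $F_j(x_r^j)$ has second moment at most $2V_j/N$. Its conditional mean is $-\sum_{i<j}F_j(x_r^i)/(M-j+1)$, which is at most $2q\sqrt{V_j}/M$ in absolute value. Subtracting the conditional means leaves a martingale, and therefore
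\begin{equation*}
\E\Big|\sum_jF_j(x_r^j)\Big|=O\left(q/\sqrt N+q^{5/2}/M\right)=O\left(q/\sqrt N\right).\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{prop:lower}
Consider an adversary that encrypts $q$ fixed distinct inputs with $x_1=0$. If $r$ is odd, or $q\leq\sqrt N$, or $q>2^8\sqrt N$, then $\E|\rho_2|=\Omega(\Gamma(q))$.
\end{proposition}
\begin{proof}
Let $r$ be odd. Then $\Lambda=N^{-k}(H_1-H_2/(N-1))$, where $H_2$ counts the pairs of queries whose differences satisfy $\delta_r=0$, and $H_1$ counts those that also satisfy $\delta_{r+1}=\delta_0$. A given pair is counted by $H_1$ with probability $1/(M-1)$. Conditionally on this, any other pair is counted by $H_1$ with probability $O(1/M)$, and by $H_2$ with probability $O(1/N)$. As $q=o(N)$, Markov's inequality shows that then $H_1=1$ and $H_2\leq N/4$ with probability $1-o(1)$. Summing over the pairs, the event $\{H_1=1,\,H_2\leq N/4\}$ has probability $\Omega(q^2/M)$. On this event $\rho_2=\Omega(M/N^k)$ by \eqref{eq:rho2}, as required.

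Let $r$ be even. Then $X'=0$ and $X=X_1+X_2/(N-1)$, where $X_1$ and $X_2$ are the numbers of colliding pairs in the sequences $(x_0^j+x_r^j)_j$ and $(x_r^j)_j$ respectively, each reduced by $\binom q2/N$. The outputs are distributed as independent uniform points conditioned on being distinct, an event of probability at least $1-q^2/(2M)$. For independent outputs $\E X_2^2\leq q^2/N$, so $\E|X_2|=O(q/\sqrt N)$ also after conditioning. By \eqref{eq:rho2},
\begin{equation}\label{eq:X1}
\E|\rho_2|\geq (M-3)N^{-k-1}\,\E|X_1|-O(q/N^k).
\end{equation}
For independent outputs, $X_1$ is the centered collision count of $q$ independent uniform elements of $G$. If $q>2^8\sqrt N$, then \cite[Lemma 3.4]{GG} states that this count exceeds $q/(10\sqrt N)$ with probability more than $1/400$. If $q\leq\sqrt N$, it is at least $1/2$ whenever there is a collision, which has probability $\Omega(q^2/N)$. Conditioning lowers these probabilities by at most $q^2/(2M)$. Hence $\E|X_1|=\Omega(\min\{q^2/N,q/\sqrt N\})$, and \eqref{eq:X1} proves the assertion for $q$ above a constant.

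For bounded $q$, let $\tau_2$ consist of the first two pairs. Then $\E[\rho_2\mid\tau_2]=(M-1)e(z_1+z_2,w_1+w_2)$, by the exact formula for $\rho_2$ with two queries. So, by \eqref{eq:e},
\begin{equation}\label{eq:q2}
\E|\rho_2|\geq\sum_{d'}|e(z_1+z_2,d')|=\Omega(N^{-k}).\qedhere
\end{equation}
\end{proof}

The main work is to show that $\rho_2$ accounts for the whole advantage.

\begin{proposition}\label{prop:main}
For every adversary, $\E|\rho-1-\rho_2|=O(q/N^{r-7})$.
\end{proposition}

We deduce this from two lemmas, which are proved in Sections \ref{sec:level} and \ref{sec:tail}. Put $s(\ell):=\lceil 2\sqrt\ell/3\rceil$.

\begin{lemma}\label{lem:level}
Fix $t\geq10$ and $\ell\geq1$. The level $\ell$ component of the density of $\Psi_t$ can be written as $\sum_{|\gamma|=\ell}c_\gamma u_\gamma$ with
\begin{equation*}
\sum_\gamma|c_\gamma|=O\left(N^{-(t-9)s(\ell)/2}\right)=O\left(N^{-\sqrt\ell/3}\right).
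\end{equation*}
\end{lemma}

\begin{lemma}\label{lem:tail}
Fix a positive integer $B$. For every adversary,
\begin{equation*}
\E\Big|\rho-\sum_{\ell\leq 9B^2}\rho_\ell\Big|=O(N^{-B}).
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Lemma \ref{lem:tail} with $B=r-7$, it suffices to bound $\E|\rho_\ell|$ for each fixed $\ell\geq3$. Here $s(\ell)\geq2$, so Lemma \ref{lem:level} gives $g_\ell=\sum c_\gamma u_\gamma$ with $\sum|c_\gamma|=O(N^{9-r})$. Also $\sum c_\gamma=\E g_\ell=0$.

Translate all inputs of $\gamma$ by a uniform element of $\Omega$, and all its outputs by an independent one. Let $\bar u_\gamma$ be the average of $u_{\gamma'}$ over the resulting $\gamma'$. By translation invariance, $g_\ell=\sum c_\gamma(\bar u_\gamma-1)$. For every $\tau$, with probability at least $1-2\ell q/M$ the translate $\gamma'$ shares no input and no output with $\tau$, and then $\E[u_{\gamma'}\mid\tau]=(M)_\ell/(M-q)_\ell\geq1$. So $\E[\bar u_\gamma\mid\tau]-1$ is at least $-2\ell q/M$. It has mean zero, and hence its mean absolute value is at most $4\ell q/M$. Thus $\E|\rho_\ell|=O(qN^{7-r})$.
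\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $r\geq12$, we have $r-7\geq k$. By \eqref{eq:adv} and Proposition \ref{prop:main},
\begin{equation*}
\Adv_r(q)=\max\tfrac12\,\E|\rho_2|+O(q/N^k).
\end{equation*}
The upper bound now follows from Proposition \ref{prop:upper}. Proposition \ref{prop:lower} gives the lower bound for $q$ above a constant, except when $r$ is even and $\sqrt N<q\leq2^8\sqrt N$. In that case the adversary uses only $\lfloor\sqrt N\rfloor$ queries. For bounded $q$ it uses two inputs with difference $d=(\delta_0,0)$, and achieves advantage $\frac12\sum_{d'}|e(d,d')|=\Omega(N^{-k})$ by \eqref{eq:e}.
\end{proof}

\section{Proof of Lemma \ref{lem:level}}\label{sec:level}
A \emph{pattern} on a finite set $J$ is a sequence $\omega=(\alpha_h,\beta_h)_{h=1}^t$ of set partitions of $J$ in which $\beta_h$ refines $\alpha_h$. The \emph{run} of $\omega$ from $z\in\Omega^J$ is defined as follows. Choose an independent uniform \emph{key} in $G$ for every block of every $\beta_h$, and let $y_h^j$ be the key of the block of $\beta_h$ containing $j$. Put
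\begin{equation*}
(x_0^j,x_1^j):=z_j,\qquad x_{h+1}^j:=x_{h-1}^j+y_h^j.
\end{equation*}
The run \emph{succeeds} if, for every $1\leq h\leq t$, the vector $x_h=(x_h^j)_j$ is constant on the blocks of $\alpha_h$. Let $p_\omega(z,w)$ be the probability that it succeeds and that $(x_t^j,x_{t+1}^j)=w_j$ for all $j$.

A sequence of partitions is \emph{admissible} if
\begin{itemize}
\item[(a)] no two indices share a block in two consecutive partitions, and
\item[(b)] no index is a singleton in two consecutive partitions.
\end{itemize}

\begin{lemma}\label{lem:mass}
If $t\geq10$, $|J|=\ell\geq1$ and $(\alpha_h)_h$ is admissible, then
\begin{equation*}
\sum_{z,w}p_\omega(z,w)\leq N^{-(t-9)s(\ell)/2}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $b_h$ be the number of blocks of $\alpha_h$, let $m_h$ be the number of classes of the join $\alpha_h\vee\alpha_{h+1}$, and put $s_h:=b_h+b_{h+1}-2m_h$. Every class of the join contains at least three blocks of the two partitions together. Otherwise it would be a block of both, which (a) and (b) exclude. Hence $s_h\geq m_h$ and $b_h+b_{h+1}\leq3s_h$. By (a), $\ell\leq b_hb_{h+1}\leq(3s_h/2)^2$, so $s_h\geq s(\ell)$. Choose $i\in\{3,\dots,t-3\}$ with $s_i$ minimal.

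The sum in the lemma is $N^{2\ell}$ times the probability that the run from a uniform $z$ succeeds. For fixed keys each round is a bijection, so $(x_i,x_{i+1})$ is uniform and independent of the keys. The conditions on these two vectors hold with probability $N^{b_i+b_{i+1}-2\ell}$.

Now expose $y_{i+1},\dots,y_{t-1}$ in this order. Let $C_h$ be the group of vectors that are constant on the blocks of $\alpha_h$. The law of $y_h$ is invariant under translation by $C_h$. So $x_{h+1}=x_{h-1}+y_h$ lies in $C_{h+1}$ with conditional probability at most $|C_h\cap C_{h+1}|/|C_h|=N^{m_h-b_h}$. Likewise, exposing $y_i,\dots,y_2$, the vector $x_{h-1}=x_{h+1}+y_h$ lies in $C_{h-1}$ with conditional probability at most $N^{m_{h-1}-b_h}$. Altogether,
\begin{equation}\label{eq:chi}
\sum_{z,w}p_\omega(z,w)\leq N^{s_i+m_i-\chi},\qquad \chi:=\sum_{h=2}^{t-1}b_h-\sum_{h=1}^{t-1}m_h.
\end{equation}
Rearranging,
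\begin{equation*}
\chi=\frac12\sum_{h=3}^{t-3}s_h+\left(b_2+\frac{b_3}2-m_1-m_2\right)+\left(b_{t-1}+\frac{b_{t-2}}2-m_{t-1}-m_{t-2}\right).
\end{equation*}
We show that the first bracket is nonnegative; the second is symmetric. Call a block of $\alpha_2$ \emph{closed} if it is a whole class of $\alpha_1\vee\alpha_2$, and let $o$ be the number of blocks of $\alpha_2$ that are not closed. Then $m_1\leq b_2-o/2$. By (a), the elements of a closed block are singletons of $\alpha_1$. So the block has at least two elements by (b), and meets at least two blocks of $\alpha_3$ by (a). Thus each class of $\alpha_2\vee\alpha_3$ contains either two blocks of $\alpha_3$, or one block of $\alpha_3$ and a block of $\alpha_2$ that is not closed. Hence $m_2\leq(b_3+o)/2$, as needed.

It follows that $s_i+m_i-\chi\leq2s_i-(t-5)s_i/2=-(t-9)s_i/2$, and \eqref{eq:chi} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:level}]
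Let $\mathcal X$ be the set of $\ell$-tuples of distinct points of $\Omega$. Consider the matrices $\Pi_\pi(z,w):=\one[\pi(z)=w]$ and $P:=\E\,\Pi_{\Psi_t}$, indexed by $\mathcal X$. Let $Q$ be the orthogonal projection on level $\ell$, which commutes with $P$. For $\nu\vdash\ell$, let $E_\nu$ be the central idempotent of $S_\ell$, acting on the coordinates. Then $E_\nu Q$ projects on $\dim S^\nu$ copies of $S^{(M-\ell,\nu)}$. By Fourier inversion, the level $\ell$ component of the density is
\begin{equation}\label{eq:inversion}
\pi\mapsto\sum_{\nu\vdash\ell}\frac{\dim S^{(M-\ell,\nu)}}{\dim S^\nu}\sum_{z,w\in\mathcal X}(E_\nu PQ)(z,w)\,\one[\pi(z)=w].
\end{equation}
Write $|A|_1$ for the sum of the absolute values of the entries of a matrix $A$. We have $\dim S^{(M-\ell,\nu)}\leq(M)_\ell$, and $E_\nu$ is a combination of $O(1)$ permutation matrices with bounded coefficients. So \eqref{eq:inversion} is a representation with $\sum|c_\gamma|=O(|PQ|_1)$.

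The rows of $Q$ have absolute sums $O(1)$. To see this, let $\mathcal L:=\frac1M\sum_\pi(I-\Pi_\pi)$, where the sum is over the transpositions. Its rows have absolute sums at most $2\ell$. The sum of the transpositions acts on $S^\lambda$ as the sum of the contents of $\lambda$. So if $\lambda$ has level $i\leq\ell$, then $\mathcal L$ acts on it as a scalar $a_\lambda=i+O(1/M)$. Let $F(x)$ be the product of $x-a_\lambda$ over all $\lambda$ of level less than $\ell$. For $\lambda$ of level $\ell$ we have $F(a_\lambda)\geq1/2$, and
\begin{equation*}
Q=I-\prod_{\lambda\text{ of level }\ell}\left(I-\frac{F(\mathcal L)}{F(a_\lambda)}\right).
\end{equation*}
This is a polynomial in $\mathcal L$ with bounded degree and bounded coefficients, which proves the assertion.

From now on, index the matrices by all of $\Omega^\ell$, extending $Q$ by zeros. Then $PQ=P_1^tQ$, where $P_1$ is the transition matrix of one round. Consider two kinds of row vectors: those that vanish on $\mathcal X$, and those that do not depend on one of the $\ell$ coordinates. Each kind is preserved by $P_1$, since $P_1$ is an average of matrices $\Pi_\pi$. Each kind is annihilated by $Q$, the second because functions of $\ell-1$ coordinates have no component of level $\ell$. So both kinds are annihilated by $P_1^jQ$ for all $j\geq0$.

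The entry of $P_1$ from $(x_{h-1},x_h)$ to $(x_h,x_{h+1})$ is the expectation of the product of the $\ell$ indicators $\one[f(x_h^j)=x_{h-1}^j+x_{h+1}^j]$. By the moment--cumulant formula, $P_1=\sum_\alpha T_\alpha$, where $\alpha$ ranges over the partitions of $\{1,\dots,\ell\}$, and the entry of $T_\alpha$ is the product of the joint cumulants of the blocks of $\alpha$. A singleton contributes $1/N$. By independence, the cumulant of a block vanishes unless $x_h$ is constant on it. Expanding the cumulants in moments, the entry of $T_\alpha$ is
\begin{equation}\label{eq:cumulant}
O\Big(\one[x_h\text{ is constant on the blocks of }\alpha]\sum_{\beta\text{ refining }\alpha}N^{-|\beta|}\,\one[x_{h-1}+x_{h+1}\text{ is constant on those of }\beta]\Big).
\end{equation}
Let $T'_\alpha$ be obtained from $T_\alpha$ by replacing with zero the entries in which $x_{h+1}^i=x_{h+1}^j$ for two indices in a common block of $\alpha$. Let $A_h$ be the sum of $T'_{\alpha_1}\cdots T'_{\alpha_h}$ over the admissible sequences of length $h$, with $A_0=I$. We claim that
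\begin{equation*}
P_1^tQ=A_hP_1^{t-h}Q\qquad(0\leq h\leq t).
\end{equation*}
To pass from $h$ to $h+1$, replace the first remaining factor $P_1$ by $\sum_\alpha T'_\alpha$. This changes nothing, since the rows of the difference vanish on $\mathcal X$. If $\alpha_h,\alpha_{h+1}$ violate (a), then $T'_{\alpha_h}T'_{\alpha_{h+1}}=0$. If they violate (b) at the index $j$, then the rows of this product do not depend on $(x_{h+1}^j,x_{h+2}^j)$, and are annihilated by $P_1^{t-h-1}Q$. This proves the claim.

Consequently $|PQ|_1=O(|A_t|_1)$. By \eqref{eq:cumulant}, the entries of $A_t$ are $O(\sum_\omega p_\omega(z,w))$, where $\omega$ ranges over the $O(1)$ patterns with $(\alpha_h)_h$ admissible. Lemma \ref{lem:mass} finishes the proof.
\end{proof}

\section{Proof of Lemma \ref{lem:tail}}\label{sec:tail}
An adversary can make many queries collide in the first or in the last round. We remove this freedom by conditioning on these two rounds, which is why Theorem \ref{thm:main} needs two more rounds than Lemma \ref{lem:level}.

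Let $t:=r-2\geq10$, and let $g'_\ell,\rho',\rho'_\ell$ be the analogues of $g_\ell,\rho,\rho_\ell$ for $\Psi_t$. Take uniform $f_1,f_r$ independent of $\pi$, and put
\begin{equation*}
\tau':=\{(\psi_{f_1}(z),\psi_{f_r}^{-1}(w))\mid(z,w)\in\tau\}.
\end{equation*}
For fixed $f_1,f_r$, this is the transcript of another adversary with a uniformly random oracle. Since the projections on levels commute with multiplication,
\begin{equation}\label{eq:outer}
\rho(\tau)=\E_{f_1,f_r}\rho'(\tau'),\qquad\rho_\ell(\tau)=\E_{f_1,f_r}\rho'_\ell(\tau').
\end{equation}
Join two pairs of a partial permutation if their inputs have the same second half, or their outputs have the same first half. Call the partial permutation \emph{$L_0$-tame} if every component of this graph has at most $L_0$ elements.

\begin{claim}\label{claim:tame}
For every fixed $B'$ there is a constant $L_0$ such that $\tau'$ is $L_0$-tame with probability $1-O(N^{-B'})$.
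\end{claim}

\begin{claim}\label{claim:cluster}
Fix $B$ and $L_0$. For every sufficiently large fixed $L$ and every adversary,
\begin{equation*}
\E\Big[\one[\tau\text{ is $L_0$-tame}]\Big(\sum_{\ell\leq L}\rho'_\ell(\tau)-\rho'(\tau)\Big)_+\Big]=O(N^{-B}).
\end{equation*}
\end{claim}

We derive the lemma from these claims and then prove the first of them. The second occupies Section \ref{sec:cluster}.

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Let $L_1:=9B^2$. Take $L_0$ from Claim \ref{claim:tame} with $B'=B+2L_1$, and then $L\geq L_1$ from Claim \ref{claim:cluster}. By Lemma \ref{lem:level}, for fixed $\ell$ we have $\rho'_\ell=O(M^\ell)$ pointwise, and $\E|\rho'_\ell|=O(N^{-\sqrt\ell/3})$. Since $\rho'\geq0$, at the argument $\tau'$ we have
\begin{equation*}
\Big(\sum_{\ell\leq L_1}\rho'_\ell-\rho'\Big)_+\leq O(M^{L_1})\,\one[\text{not tame}]+\one[\text{tame}]\Big(\sum_{\ell\leq L}\rho'_\ell-\rho'\Big)_++\sum_{L_1<\ell\leq L}|\rho'_\ell|.
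\end{equation*}
Each term on the right has expectation $O(N^{-B})$. By \eqref{eq:outer} and convexity, the positive part of $\sum_{\ell\leq L_1}\rho_\ell-\rho$ has expectation $O(N^{-B})$. This variable has mean zero, so the same holds for its absolute value.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:tame}]
Given the past, a query has a prescribed value of $(x_1,x_r)$ with probability at most $2/N$. So the probability that some value is shared by $b$ queries is at most $M(2\eta)^b$, which is $O(N^{-B'})$ for a large constant $b$. Fix a transcript $\tau$ for which this does not happen.

If $\tau'$ is not tame, there is a tree on $L_0+1$ queries in which every edge $\{i,j\}$ is assigned one of the following two types, and satisfies the corresponding conditions:
\begin{align*}
x_1^i\neq x_1^j&\quad\text{and}\quad f_1(x_1^i)+f_1(x_1^j)=x_0^i+x_0^j,\\
x_r^i\neq x_r^j&\quad\text{and}\quad f_r(x_r^i)+f_r(x_r^j)=x_{r+1}^i+x_{r+1}^j.
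\end{align*}
The inequalities hold because the inputs are distinct and so are the outputs. Regard the values of $f_1,f_r$ as unknowns, and consider the trees whose system of equations is solvable and has rank $d$. Each such system holds with probability $N^{-d}$.

There are $O(q^{d+1})$ such trees. Indeed, grow the tree one leaf at a time. There are at most $q$ choices for the root, and for each leaf that increases the rank. If a leaf $j$, say of the first type, does not increase the rank, then the unknown $f_1(x_1^j)$ has already occurred. So there are $O(1)$ choices for $x_1^j$, and solvability determines $x_0^j$, and hence $j$.

At most $2d$ unknowns occur in the system. So at most $b(2d)^2$ vertices meet edges of both types. A subtree with edges of only the first type has at most $2d$ vertices: in a solution they share the value $x_0+f_1(x_1)$, so their values of $x_1$ are distinct. The same holds for the second type. Unless the whole tree has one type, each maximal subtree of one type contains a vertex that meets both types. Hence $L_0+1\leq16bd^3$.

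The probability that $\tau'$ is not tame is therefore $O(q\,\eta^{(L_0/16b)^{1/3}})$, which is $O(N^{-B'})$ for large $L_0$.
\end{proof}

\section{Proof of Claim \ref{claim:cluster}}\label{sec:cluster}
In this section $A,S,U$ denote $L_0$-tame partial permutations of size at most $q$. This class is closed under taking subsets. Put
\begin{equation*}
R(A):=M^{|A|}\Pr(A\subseteq\Psi_t),\qquad R_L(A):=M^{|A|}\sum_{\ell\leq L}\E\left[g'_\ell(\pi)\one[A\subseteq\pi]\right].
\end{equation*}
These agree for $|A|\leq L$. For $|A|=q$, multiplying them by $(M)_q/M^q\leq1$ gives $\rho'$ and $\sum_{\ell\leq L}\rho'_\ell$. It thus suffices to find a function $Z\leq R$ with
\begin{equation}\label{eq:goal}
\E\left[\one[\tau\text{ tame}]\,|Z(\tau)-R_L(\tau)|\right]=O(N^{-B}).
\end{equation}
We will approximate both functions by the same expression in the cumulants of order at most $L$.

\subsection*{A norm on set functions}
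Functions of $S$ form a commutative algebra under the product $(\varphi*\varphi')(S):=\sum_{U\subseteq S}\varphi(U)\varphi'(S\setminus U)$. Its unit $\iota$ is the indicator of the empty set. We take $\exp$ and $\log$ in this algebra, where their series are finite. Write $\widehat\varphi(A):=\sum_{S\subseteq A}\varphi(S)$. If $\varphi(\emptyset)=0$, then $Y_\varphi:=\widehat{\exp\varphi}$ evaluated at $A$ is the sum of $\prod_i\varphi(S_i)$ over all families of disjoint nonempty subsets $S_i$ of $A$. So for $a\in A$,
\begin{equation}\label{eq:Y}
Y_\varphi(A)=Y_\varphi(A\setminus\{a\})+\sum_{a\in S\subseteq A}\varphi(S)\,Y_\varphi(A\setminus S).
\end{equation}
Let $\|\varphi\|$ be the infimum of $\sum_UW(U)M^{-|U|}$ over all nonnegative functions $F,W$ such that, for all $S,U,A$,
\begin{equation*}
|\varphi(S)|\leq\sum_{U\subseteq S}F(U,S),\qquad\sum_{S:\,U\subseteq S\subseteq A}F(U,S)\leq W(U).
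\end{equation*}
The part $U$ of $S$ is thus paid for by its probability of occurring, and the rest of $S$ is counted in the worst case. By \eqref{eq:contain},
\begin{equation}\label{eq:norm}
\E\left[\one[\tau\text{ tame}]\,|\widehat\varphi(\tau)|\right]\leq2\|\varphi\|.
\end{equation}
The norm is monotone in $|\varphi|$, and $\|\iota\|\leq1$. It is also submultiplicative. Given $F,W$ for $\varphi$ and $F',W'$ for $\varphi'$, use $W*W'$ together with the function
\begin{equation*}
(U,S)\mapsto\sum_{S'\subseteq S}F(U\cap S',S')\,F'(U\setminus S',S\setminus S').
\end{equation*}
Put $\theta:=N^{1/(12\sqrt L)}$, with $L$ so large that $\theta\eta=o(1)$. Let $\|\varphi\|_\theta$ be the norm of $S\mapsto\theta^{|S|}\varphi(S)$, which is again submultiplicative.

\subsection*{The cumulants}
Define $D$ by $\widehat D=R_L$. Then $D(\emptyset)=1$, and $D$ vanishes on singletons. Let $K$ equal $\log D$ on sets of size at most $L$, and $0$ on larger sets.

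\begin{lemma}\label{lem:K}
We have $\|K\|=o(1)$ and $\|\exp K-D\|=O(N^{-\sqrt L/12})$. Moreover, $Y_K(A)=R(A)$ for $|A|\leq L$.
\end{lemma}
\begin{proof}
For a partial permutation $\gamma$ of size $\ell\leq L$, define $D_\gamma$ by $\widehat{D_\gamma}(S)=M^{|S|}\Pr(S\subseteq\pi\mid\gamma\subseteq\pi)$. Split $S$ into $S\cap\gamma$, the set $S_1$ of other pairs that share an input or an output with $\gamma$, and the rest $S_0$. Let $\sigma(j):=M^j/(M-\ell)_j$. Then $\widehat{D_\gamma}(S)=M^{|S\cap\gamma|}\one[S_1=\emptyset]\,\sigma(|S_0|)$. By M\"obius inversion, with $\Delta$ the forward difference operator,
\begin{equation*}
D_\gamma(S)=(M-1)^{|S\cap\gamma|}(-1)^{|S_1|}\,\Delta^{|S_0|}\sigma(0).
\end{equation*}
We have $\Delta\sigma(j)=\sigma(j)\left(\frac M{M-\ell-j}-1\right)$, and on $\{0,\dots,N\}$ the last factor has nonnegative differences of all orders. By the Leibniz rule and induction, so does $\sigma$. Using $\binom qj\leq\eta^j\binom Nj$,
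\begin{equation*}
\sum_{j\geq1}\binom qj\theta^j\Delta^j\sigma(0)\leq\theta\eta\sum_{j=0}^N\binom Nj\Delta^j\sigma(0)=\theta\eta\,\sigma(N)=O(\theta\eta).
\end{equation*}
At most $2\ell$ pairs of any $A$ share an input or an output with $\gamma$. Taking $U=S\cap\gamma$ in the definition of the norm, we get $\|D_\gamma\|_\theta=O(\theta^{2\ell})=O(N^{\sqrt\ell/6})$ and $\|D_\emptyset-\iota\|_\theta=O(\theta\eta)$.

By Lemma \ref{lem:level}, $D=D_\emptyset+\sum_{1\leq|\gamma|\leq L}c_\gamma D_\gamma$, where the coefficients with $|\gamma|=\ell$ have absolute sum $O(N^{-\sqrt\ell/3})$. Hence $\|D-\iota\|_\theta=o(1)$. It follows that $\|K\|\leq\|K\|_\theta\leq\|\log D\|_\theta=o(1)$, and that $\|\exp K-D\|_\theta=O(1)$. The functions $\exp K$ and $D$ agree on sets of size at most $L$. This gives the last assertion, and also $\|\exp K-D\|=O(\theta^{-L})$.
\end{proof}

\subsection*{The cluster expansion}
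A \emph{configuration} $x$ on $A$ assigns to each pair of $A$ a sequence $(x_0,\dots,x_{t+1})$ leading from its input to its output. Its weight $\mu(x)$ is $M^{|A|}$ times the probability that all these sequences are paths of $\Psi_t$, so that $R(A)=\sum_x\mu(x)$. We consider only configurations of positive weight.

A path visits the \emph{vertices} $(h,x_h)$, $1\leq h\leq t$, and $V(x)$ is the set of vertices visited by $x$. Joining paths that share a vertex splits $x$ into connected components, called \emph{clusters}. Distinct clusters involve distinct values of the round functions, so $\mu$ is multiplicative over clusters. Let $Z(A)\leq R(A)$ be the total weight of the configurations whose clusters all have at most $L$ paths.

Call a pattern \emph{connected} if $\alpha_1\vee\dots\vee\alpha_t$ has a single class. For a sufficiently large constant $C$, put
\begin{equation*}
T(S):=C\,\one[L<|S|\leq2L]\sum M^{|S|}p_\omega(z,w).
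\end{equation*}
The sum is over all enumerations $(z_j,w_j)_j$ of $S$, and all connected patterns $\omega$ on $\{1,\dots,|S|\}$ for which $(\beta_h)_h$ satisfies condition (a) of Section \ref{sec:level}.

\begin{lemma}\label{lem:Z}
$|Z-Y_K|\leq Y_{|K|+T}-Y_{|K|}$.
\end{lemma}
\begin{proof}
Fix a linear order of the vertices. Let $Z(A;V)$ be the part of $Z(A)$ that comes from configurations avoiding the vertex set $V$. Below, $x$ ranges over the single clusters on sets $S\subseteq A$ with $|S|\leq L$. Separating the cluster of a given $a\in A$ yields
\begin{equation*}
Z(A)=\sum_{S\ni a}\sum_x\mu(x)\,Z(A\setminus S;V(x)).
\end{equation*}
Separating the cluster through the smallest visited vertex of $V$ yields
\begin{equation*}
Z(A;V)=Z(A)-\sum_{v\in V}\sum_S\sum_{\substack{x:\ v\in V(x)\\ V(x)\cap V_{<v}=\emptyset}}\mu(x)\,Z\left(A\setminus S;V_{<v}\cup V(x)\right).
\end{equation*}
Start with the first identity. Apply the second repeatedly to every term that has an avoidance condition and from which at most $L$ pairs have been removed. The result is
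\begin{equation}\label{eq:cavity}
Z(A)=\sum_{a\in S\subseteq A,\ |S|\leq L}K_a(S)\,Z(A\setminus S)+\mathrm{Rem},
\end{equation}
where $K_a(S)$ does not depend on $A$. The remainder is a sum of terms $\pm\mu(x^1)\cdots\mu(x^m)Z(A\setminus S;V)$ with $a\in S$ and $L<|S|\leq2L$. Here $x^1,\dots,x^m$ are clusters on the parts of a partition of $S$, and each one after the first shares a vertex with an earlier one. Each family of clusters occurs $O(1)$ times.

Given such a family, enumerate $S$. Let $\alpha_h$ group the paths by their value of $x_h$, and let $\beta_h$ group them by this value and by their cluster. This pattern is connected. Two paths in one cluster cannot agree in two consecutive positions, since their inputs differ, so $(\beta_h)_h$ satisfies (a). Moreover, $\prod_i\mu(x^i)=M^{|S|}N^{-\sum_h|\beta_h|}$ is $M^{|S|}$ times the probability that the run of the pattern produces exactly these paths. Hence
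\begin{equation*}
|\mathrm{Rem}|\leq\sum_{a\in S\subseteq A}T(S)\,Z(A\setminus S).
\end{equation*}

For $|A|\leq L$ there is no remainder, and $Z(A)=R(A)=Y_K(A)$. Comparing \eqref{eq:cavity} with \eqref{eq:Y}, by induction on $|S|$, we find that $K_a(\{a\})=1$ and that $K_a(S)=K(S)$ for $2\leq|S|\leq L$. Induction on $|A|$ now gives $Z\leq Y_{|K|+T}$. Therefore $\mathcal E:=|Z-Y_K|$ satisfies $\mathcal E(\emptyset)=0$ and
\begin{equation*}
\mathcal E(A)\leq\mathcal E(A\setminus\{a\})+\sum_{a\in S\subseteq A}\left(|K(S)|\,\mathcal E(A\setminus S)+T(S)\,Y_{|K|+T}(A\setminus S)\right).
\end{equation*}
By \eqref{eq:Y}, the function $Y_{|K|+T}-Y_{|K|}$ satisfies this recursion with equality, and a further induction proves the lemma.
\end{proof}

\subsection*{Large patterns}
We bound $T$ by removing indices from a pattern until Lemma \ref{lem:mass} applies. Two indices are \emph{linked at $h$} if they share a block of $\alpha_h$. The \emph{components} of a pattern are the classes of $\alpha_1\vee\dots\vee\alpha_t$.

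\begin{lemma}\label{lem:peel}
Suppose that the index $j$ is a singleton in both $\beta_i$ and $\beta_{i+1}$. Let $\omega',z',w'$ be obtained from $\omega,z,w$ by deleting $j$. Suppose that $m$ components of $\omega'$ are linked to $j$, but are not linked to it at $1$ or at $t$. Then
\begin{equation*}
M\,p_\omega(z,w)\leq N^{-m}p_{\omega'}(z',w').
\end{equation*}
\end{lemma}
\begin{proof}
Choose all the keys except $y_i^j$ and $y_{i+1}^j$. Compute $x_0^j,\dots,x_i^j$ forward from $z_j$, and $x_{t+1}^j,\dots,x_{i+1}^j$ backward from $w_j$. Exactly one of the $M$ values of the two missing keys joins these two halves. So $Mp_\omega(z,w)$ is the probability that the event defining $p_{\omega'}(z',w')$ occurs, and that the sequence $x^j$ just computed satisfies all the links of $j$. We bound the conditional probability of the second event given the first.

For each of the $m$ components $\mathcal C$, choose a position $h_{\mathcal C}$ at which it is linked to $j$. Take the smallest such position if it is at most $i$, and the largest otherwise. Thus $2\leq h_{\mathcal C}\leq t-1$. Take independent uniform $v_{\mathcal C}\in G$, and add $v_{\mathcal C}$ to all keys used by $\mathcal C$ in rounds $h_{\mathcal C}-1$ and $h_{\mathcal C}+1$. On the paths of $\mathcal C$, this adds $v_{\mathcal C}$ at position $h_{\mathcal C}$ and changes nothing else. So it preserves the first event and the conditional law of the keys.

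Suppose that $h_{\mathcal C}\leq i$. Then $j$ shares no key with $\mathcal C$ in round $h_{\mathcal C}-1$. So the only key of $j$ that $v_{\mathcal C}$ can change is in round $h_{\mathcal C}+1\leq i+1$, and $v_{\mathcal C}$ can affect $x_h^j$ only for $h_{\mathcal C}<h\leq i$. Symmetrically, if $h_{\mathcal C}>i$, then $v_{\mathcal C}$ can affect $x_h^j$ only for $i<h<h_{\mathcal C}$.

Order the components of the first kind by increasing $h_{\mathcal C}$, and those of the second kind by decreasing $h_{\mathcal C}$. The $m$ chosen links then form a triangular system of equations in the $v_{\mathcal C}$, with unit diagonal. It holds with probability $N^{-m}$.
\end{proof}

\begin{lemma}\label{lem:T}
If $L$ is sufficiently large in terms of $B$, $L_0$ and $\varepsilon$, then $\|T\|=O(N^{-B})$.
\end{lemma}
\begin{proof}
There are $O(1)$ patterns in the definition of $T$, so we may treat a single pattern $\omega$, on a set $J$. Repeatedly delete an index that is a singleton in two consecutive partitions $\beta_h$ of the current pattern. Let $\omega_0$ be the final pattern, and $J_0$ its index set. Its partitions $\beta_h$ are admissible, and replacing $\alpha_h$ by $\beta_h$ can only increase $p_{\omega_0}$. So Lemma \ref{lem:mass} gives
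\begin{equation}\label{eq:core}
\sum_{z,w}p_{\omega_0}(z,w)\leq N^{-\sqrt{|J_0|}/3}.
\end{equation}
This also holds for $J_0=\emptyset$, where the sum is $1$.

For $J_0\subseteq J'\subseteq J$, consider the graph on $J'$ in which linked indices are adjacent and $J_0$ is a clique. Let $d^*(J')$ be its number of connected components. Define $d(J')$ in the same way, using only the links at $1$ and $t$, and the clique $J_0$.

Consider a deletion step from $J'$ to $J''=J'\setminus\{j\}$. Suppose that $j$ is linked to $m_1$ of the $d^*(J'')$ components, and that it is linked at $1$ or $t$ to $m_2$ of them. Then $d^*(J')-d^*(J'')=1-m_1$ and $d(J')-d(J'')\leq1-m_2$. So $d-d^*$ decreases by at most $m_1-m_2$ in this step. On the other hand, Lemma \ref{lem:peel} applies with $m\geq m_1-m_2$, because the components of the pattern on $J''$ refine those of the graph. Since $d(J_0)=d^*(J_0)$ and $d^*(J)=1$, we obtain, with $d:=d(J)$,
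\begin{equation*}
M^{|J|}p_\omega(z,w)\leq N^{1-d}M^{|J_0|}\,p_{\omega_0}(z|_{J_0},w|_{J_0}).
\end{equation*}

If $p_\omega(z,w)>0$, then pairs linked at $1$ have the same $x_1$, and pairs linked at $t$ have the same $x_t$. By tameness, once the pairs indexed by $J_0$ are given, any $A$ contains only $O(q^d)$ such tuples. For the same reason, there are none unless $|J|\leq L_0(d+|J_0|)$. In the definition of the norm, let $U$ be the set of pairs indexed by $J_0$. By \eqref{eq:core}, the contribution of $\omega$ to $\|T\|$ is
\begin{equation*}
O\left(N\eta^dN^{-\sqrt{|J_0|}/3}\right).
\end{equation*}
As $|J|>L$, one of $d$ and $|J_0|$ exceeds $L/(2L_0)$. Since $\eta\leq N^{-\varepsilon}$, this bound is $O(N^{-B})$ for large $L$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:cluster}]
We have $|Z-R_L|\leq|Z-Y_K|+|Y_K-\widehat D|$. By Lemma \ref{lem:Z} and \eqref{eq:norm}, the left side of \eqref{eq:goal} is at most
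\begin{equation*}
2\,\big\|\exp(|K|+T)-\exp|K|\big\|+2\,\|\exp K-D\|\leq2e^{\|K\|}\left(e^{\|T\|}-1\right)+2\,\|\exp K-D\|.
\end{equation*}
By Lemmas \ref{lem:K} and \ref{lem:T}, this is $O(N^{-B})$ for every sufficiently large fixed $L$.
\end{proof}

\appendix
\section{Proof of \eqref{eq:two}}
The difference of two distinct states is a Markov chain on $\Omega\setminus\{0\}$. One round sends $(u,v)$ to $(0,u)$ if $v=0$, and otherwise to $(v,v')$ with $v'$ uniform. Let $\mathcal T$ be its transition operator on functions of $(u,v)$. Let $\zeta(v):=\one[v=0]-\frac1{N+1}$, and let $\phi$ be any function on $G$ with $\phi(0)=0$ and sum zero. Checking the cases $v=0$ and $v\neq0$ gives
\begin{equation*}
\mathcal T[\phi(v)]=\one[v=0]\,\phi(u),\qquad\mathcal T\big[\one[v=0]\,\phi(u)\big]=\frac{\phi(v)}N,\qquad\mathcal T[\zeta(v)]=-\frac{\zeta(v)}N.
\end{equation*}
Let $d'=(a,b)\neq0$. The function $\mathcal T\one_{d'}$ equals $\one[v=a]/N$ if $a\neq0$, and $\one[v=0,\,u=b]$ if $a=0$. In both cases,
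\begin{equation*}
\mathcal T\one_{d'}=\frac1{M-1}+\frac{\kappa(v,a)}N+\one[a=0]\,\one[v=0]\,\kappa(u,b)+\frac{N+1}{N(N-1)}\,\zeta(a)\zeta(v).
\end{equation*}
Apply $\mathcal T^{r-1}$ and evaluate at $d$. The two middle terms give $e_0(d,d')$, since $\mathcal T^2$ multiplies each of them by $1/N$. The last term gives $O(N^{-r})$. This proves \eqref{eq:e}.

For \eqref{eq:g2}, use \eqref{eq:inversion} with $\ell=2$ and $t=r$. A single output of $\Psi_r$ is uniform, so $P$ annihilates level $1$. Hence $PQ$ is $P$ minus the projection on the constants. By translation invariance,
\begin{equation*}
(PQ)(z,w)=\frac1M\,e(z_1+z_2,w_1+w_2).
\end{equation*}
This is symmetric in $z_1,z_2$, so only $\nu=(2)$ contributes. Since $\dim S^{(M-2,2)}=M(M-3)/2$, and each unordered pair is counted twice, \eqref{eq:g2} follows.

\end{document}
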